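\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\p{\partial}
\def\ep{\epsilon}
\def\T{\mathbf{T}}
\def\bv{\mathbf{v}}
\def\M{\mathsf{M}}
\def\w{\mathsf{w}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fd{\mathfrak{d}}
\def\CC{\mathcal{C}}
\def\lin{\mathrm{lin}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Vlasov-Maxwell system at the speed of light]{Global solutions of the Vlasov-Maxwell system with particles at the speed of light}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence near vacuum for the Vlasov-Maxwell system when particles can reach and exceed the speed of light, as they do in the nonrelativistic model and in a dielectric. In dimension three we treat small compactly supported distributions that satisfy an explicit open condition. It holds for thin beams whose speeds range across the speed of light. In dimensions $d\geq4$ we treat all small distributions with polynomial tails, and fields of any size. Unlike in the theorems of Glassey-Strauss \cite{GS87} and Bigorgne \cite{Bhigh}, the particles need not be slower than light.
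\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the long time behavior of a dilute collisionless plasma whose particles can keep pace with electromagnetic waves. This happens in the nonrelativistic Vlasov-Maxwell system, where velocities are unbounded. It also happens for relativistic particles in a medium of refractive index larger than one, where it causes Cherenkov radiation. Our goal is to construct global classical solutions near vacuum in this regime.

\subsection{The PDE formulation}
Let $x,p\in\R^d$, $d\geq3$, and normalize the speed of the waves to be one. A particle of momentum $p$ has velocity $v=\nabla H(p)$. We assume that $H$ is smooth and that $\M:=\nabla^2H$ satisfies
\begin{equation}\label{H}
\M(p)>0,\qquad |\nabla^\alpha\M(p)|\leq C_\alpha\quad(|\alpha|\geq0),\qquad |\M(p)^{-1}|\leq C\jb p^{C}.
\end{equation}
The main examples are the Newtonian law $H=|p|^2/2$ and the relativistic law $H=c\sqrt{c^2+|p|^2}$. In the latter, $c>1$ describes a nondispersive dielectric.

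We use the metric $\mathrm{diag}(-1,1,\dots,1)$ and write $x^0=t$, $\bv=(1,v)$. The field is a two-form $F$, with $E_i=F_{i0}$ and $B_{ik}=F_{ik}$. The Vlasov-Maxwell system is
\begin{equation}\label{VM}
\left\{\begin{aligned}
&\p_tf+v\cdot\nabla_xf+(E_i+B_{ik}v^k)\p_{p_i}f=0,\\
&\p^\mu F_{\nu\mu}=J_\nu,\qquad dF=0,\qquad J^\mu=(\rho,j)^\mu=\int_{\R^d}\bv^\mu f\,dp .
\end{aligned}\right.
\end{equation}
When $d=3$ we identify $B$ with a vector, and the force is $E+v\times B$. Maxwell's equations consist of the evolution equations
\begin{equation}\label{evol}
\p_tE_i=\p_kB_{ik}-j_i,\qquad \p_tB_{ik}=\p_kE_i-\p_iE_k,
\end{equation}
and the constraints $\operatorname{div}E=\rho$, $dB=0$. Initial data are always assumed to satisfy the constraints, which propagate whenever $\p_\mu J^\mu=0$.

\subsection{Previous results}
For the relativistic system in vacuum ($c=1$), every particle is slower than light. This separation of speeds underlies the field representation of Glassey-Strauss \cite{GS86} and the smoothing effect of Bouchut-Golse-Pallard \cite{BGP}. Global solutions for small compactly supported data in dimension three were obtained by Glassey-Strauss \cite{GS87}. The support assumptions were relaxed by Schaeffer \cite{Sch} and removed by Bigorgne \cite{B3d} and Wang \cite{Wang}. Large fields were allowed by Wei-Yang \cite{WY} and Bigorgne \cite{Bscat}, and dimensions $d\geq4$ were treated by Bigorgne \cite{Bhigh}. Large data global existence in dimension three was announced in \cite{OAI}.

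Much less is known for the Newtonian law. Local classical solutions were constructed by Wollman \cite{Wol}, Asano \cite{As} and Degond \cite{Deg}, and global weak solutions by DiPerna-Lions \cite{DL}. The small data theorem \cite[Theorem 4]{GS87} and the scattering theory of Pankavich and Ben-Artzi \cite{PB} apply to this law provided all speeds stay strictly below one. In one and one-half dimensions, Glassey-Pankavich-Schaeffer \cite{GPS} controlled derivatives away from the critical velocity and proved global existence under a symmetry assumption. The recent preprint \cite{Blow} reports finite time gradient blow-up for the nonrelativistic system. To our knowledge, no global existence theorem near vacuum without symmetry is available in any dimension $d\geq3$ when the velocity support crosses the unit sphere.

\subsection{The main results}
Let $d=3$ and $g\in C_c^\infty(\R^6)$. Let $\mathcal V=\{v(p):(x,p)\in\operatorname{supp}g\}$, and let $R(w)\,dw$ be the image of $g\,dx\,dp$ under $(x,p)\mapsto v(p)$. For $\omega\in\Sp$ we define
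\begin{equation}\label{defC}
\CC(\omega):=-\Delta_{\Sp}\int_{w\cdot\omega>1}R(w)\,dw=\int_{\omega^\perp}\big(2R+|b|^2\,\omega\cdot\nabla R\big)(\omega+b)\,db .
\end{equation}
The first integral is the charge that outruns a plane wave of direction $\omega$. The equality follows by applying
$\Delta_{\Sp}\psi(w\cdot\omega)=(|w|^2-(w\cdot\omega)^2)\psi''-2(w\cdot\omega)\psi'$ to $\psi=\mathbf 1_{(1,\infty)}$. Below, $r=|x|$ and $\tau=1+t$.

\begin{theorem}\label{thm3}
Let $d=3$ and let $H$ be radial. Let $(g,E_0,B_0)$ be smooth initial data such that $g$ has compact support and, for some $Q_0\in\R$ and all $\alpha$,
\begin{equation}\label{data3}
|\nabla^\alpha(E_0-Q_0\,x\jb x^{-3})|+|\nabla^\alpha B_0|\leq C_\alpha\jb x^{-3-|\alpha|}.
\end{equation}
Assume that
\begin{equation}\label{cond}
\CC(\omega)\neq0\qquad\text{for every }\omega\in\mathcal V\cap\Sp .
\end{equation}
Then for all sufficiently small $\ep>0$, the smooth solution of \eqref{VM} with data $\ep(g,E_0,B_0)$ exists for all $t\geq0$, and
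\[
|F|\lesssim\ep\jb{t+r}^{-1}\jb{t-r}^{-3/4},\qquad |J|\lesssim\ep\tau^{-3},\qquad |\nabla_xf|+\tau^{-1}|\nabla_pf|\lesssim\ep .
\]
Moreover, $|x-tv|\lesssim1+\ep\log^2\tau$ on $\operatorname{supp}f$, and the momentum of each particle converges as $t\to\infty$.
\end{theorem}

\begin{remark}
By the second formula in \eqref{defC}, condition \eqref{cond} survives $C^1$-small perturbations of $g$ that enlarge the support only slightly. It holds for thin beams. Indeed, take
\[
R(w)=R_1(w_1)\,\eta^{-2}\chi(w'/\eta),\qquad \mathcal V=\operatorname{supp}R,
\]
where $R_1\in C_c^\infty((0,\infty))$, $R_1(1)>0$, and $\chi\in C_c^\infty(\R^2)$ has integral one. As $\eta\to0$, the set $\mathcal V\cap\Sp$ shrinks to $e_1$. Near $e_1$, the first integral in \eqref{defC} converges in $C^2$ to $\int_{1/\omega_1}^\infty R_1$. Hence $\CC\to2R_1(1)$ on $\mathcal V\cap\Sp$.

Since $\CC$ has mean zero, \eqref{cond} fails if $\mathcal V$ contains the whole sphere. We make no claim about three dimensional data that violate \eqref{cond}.
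\end{remark}

In higher dimensions no such condition is needed. Set $n=\max\{4,\lfloor d/2\rfloor+2\}$ and $N=2n$.

\begin{theorem}\label{thm4}
Let $d\geq4$ and $0<\theta<1/2$. There is $\kappa=\kappa(d,H)$ with the following property. For every $\Lambda\geq1$ there is $\ep_0>0$ such that, if the initial data satisfy $f_0\in C^N$ and
\begin{equation}\label{data4}
\sum_{|\alpha|\leq N}\|\jb x^{\theta+|\alpha|}\nabla^\alpha F_0\|_{L^2}\leq\Lambda,\qquad
\sum_{|\alpha|\leq N}\|\jb{x,p}^{\kappa}\nabla_{x,p}^\alpha f_0\|_{L^\infty}\leq\ep\leq\ep_0,
\end{equation}
then \eqref{VM} has a global classical solution. It is unique among $C^1$ solutions with $F\in L^\infty_{\rm loc}([0,\infty);L^2\cap L^\infty)$. With constants depending on $\Lambda$,
\[
|F|\lesssim\jb{t+r}^{-(d-1)/2}\jb{t-r}^{-1/2-\theta},\qquad |J|\lesssim\ep\jb{t+r}^{-d}.
\]
Moreover, there are a function $f_\infty$ and a source-free Maxwell field $F_\infty$ such that
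\[
\sup_{x,p}|f(t,x+tv,p)-f_\infty(x,p)|\lesssim\ep\tau^{-\theta},\qquad \|(F-F_\infty)(t)\|_{L^2}\lesssim\ep\tau^{1-d/2}.
\]
\end{theorem}

Theorem \ref{thm4} allows Maxwellian tails and nonzero total charge.

\subsection{Main ideas of the proof}
Without separation of speeds the field does not gain a derivative, so we close $L^2$ estimates for $f$ and $F$ at the same order. Since $\nabla_pf$ grows like $t$, we must integrate $t$ times the gradient of the force along each particle. The difficulty comes from particles that travel with the light cone.

\subsubsection{Vector fields and null structure}
We use Klainerman's vector fields \cite{Kl}, lifted to phase space in the spirit of Fajman-Joudioux-Smulevici \cite{FJS}. The system is not Lorentz invariant in general. However, Lorentz transformations map lines to lines, so they act projectively on all velocities and preserve free transport. The commutators are again Lorentz forces.

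A particle with $x=tv$ feels only the contraction $\Theta_\nu=F_{\nu\mu}x^\mu$, which near the cone is much smaller than $t|F|$. For $c=1$, the null structure of the Lorentz force and the triangular form of the commuted equations were developed by Bigorgne \cite{Bhigh,Bscat,Bwave}.

\subsubsection{The Cherenkov wake in dimension three}
The null structure still leaves a coefficient of size at least $1/t$ near the cone. We show that particles do not stay there. The superluminal particles leave a wake
\[
x\cdot E\approx\frac{\ep\,\CC(x/r)}{4\pi}\,\frac{\log t}{t}\qquad\text{near }r=t.
\]
Under \eqref{cond}, it drives the radial part of $x-tv$ to size $\ep\log^2t$. Each particle then crosses a layer of that width at most once, and transversally.

\subsubsection{Crossing estimate in higher dimensions}
When $d\geq4$ the coefficient is integrable in time, but it is proportional to the unbounded weight $|x-tv|$. We show that particles with large $|x-tv|$ pass through the cone fast enough to cancel this factor.

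\subsection{Notation}
We write $\jb x=(1+|x|^2)^{1/2}$, $\Box=\p_t^2-\Delta$, and
\[
u=r-t,\qquad \ell=\log(e+t),\qquad z=x-tv,\qquad \w=\jb{z,p}.
\]
The symbol $\p$ denotes any derivative in $(t,x)$. For a two-form $G$ we set
\[
K_\nu[G]=G_{\nu\mu}\bv^\mu,\qquad \Theta_\nu[G]=G_{\nu\mu}x^\mu,\qquad \T_G=\p_t+v\cdot\nabla_x+K_i[G]\p_{p_i}.
\]
Characteristics are denoted by $(X(t),P(t))$, and $V=v(P)$. Since $\M$ is symmetric, $\p_{p_i}K_i[G]=0$. Thus the flow preserves $dx\,dp$, and solutions of $\T_Gf=0$ have a conserved current.

\subsection{Organization}
\begin{enumerate}
\item[$\bullet$] Section \ref{prel} commutes the equations and reduces both theorems to the later propositions.
\item[$\bullet$] Section \ref{maxwell} proves weighted estimates for Maxwell's equations.
\item[$\bullet$] Sections \ref{wake}, \ref{char} and \ref{energy} estimate the field, the characteristics and the distribution when $d=3$.
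\item[$\bullet$] Section \ref{high} estimates the distribution when $d\geq4$.
\end{enumerate}

\section{Preliminary}\label{prel}

\subsection{Vector fields for the Vlasov-Maxwell system}
Let $Z$ range over the translations $\p_\mu$ and the homogeneous fields $\Omega_{\mu\nu}=x_\mu\p_\nu-x_\nu\p_\mu$ and $S=x^\mu\p_\mu$. The identity $x^\mu x_\mu\p_\nu=x_\nu S+x^\mu\Omega_{\mu\nu}$ gives
\begin{equation}\label{gain}
\jb u|\p\phi|\lesssim\sum_Z|Z\phi|.
\end{equation}
For a word $I$ in these fields, $|I|$ is its length and $k(I)$ is the number of its homogeneous letters. We write $I'\subset I$ if $I'$ is obtained from $I$ by deleting letters (possibly none). Let $F^I=\mathcal L_Z^IF$ be the iterated Lie derivative. If $F$ solves Maxwell's equations with current $J$, then $F^I$ solves them with a current whose components are constant combinations of the $Z^{I'}J^\mu$, $I'\subset I$.

Given $Z$, let $A^\mu{}_\nu=\p_\nu Z^\mu$, a constant matrix, and let $c_Z=(A\bv)^0$. We define the lift
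\[
\hat Z=Z+y_Z(p)\cdot\nabla_p,\qquad (\M y_Z)^i=(A\bv)^i-c_Zv^i .
\]
Then $\hat Z\bv=A\bv-c_Z\bv$, and therefore
\begin{equation}\label{lift}
[\T_0,\hat Z]=c_Z\T_0,\qquad \hat ZK_\nu[G]=K_\nu[\mathcal L_ZG]-A^\mu{}_\nu K_\mu[G]-c_ZK_\nu[G].
\end{equation}
By \eqref{H}, $y_Z$ and $c_Z$ belong to the algebra $\mathcal P$ of smooth functions of $p$ with polynomially bounded derivatives of all orders. Both vanish if $Z$ is a translation.

For $\gamma\in\mathcal P$ we have $Z\int\gamma f\,dp=\int(\gamma\hat Zf+\operatorname{div}_p(\gamma y_Z)f)\,dp$. Hence, for a large fixed $q=q(d,H)$,
\begin{equation}\label{moments}
|Z^IJ|\lesssim\sum_{I'\subset I}\int\jb p^q|\hat Z^{I'}f|\,dp,\qquad |I|\leq N.
\end{equation}
There is also $\kappa_1=\kappa_1(d,H)\geq2$ such that
\begin{equation}\label{average}
\int\w^{-\kappa_1}dp\lesssim\jb{t+r}^{-d}.
\end{equation}
Indeed, for $t\geq1$ the map $p\mapsto z$ is injective with Jacobian $t^d\det\M$. So a large negative power of $\w$ has integral $O(\tau^{-d})$. Then use $\jb{t+r}\lesssim\tau\w$.

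To control $\nabla_pf$ we use the Galilean type fields (cf.\ \cite{Wong}), divided by $\tau$:
\[
D_i=\M_{il}\p_{x_l}+\tau^{-1}\p_{p_i},\qquad\text{so that}\qquad \p_{p_i}=\tau(D_i-\M_{il}\p_{x_l}).
\]
They commute with each other and with $\nabla_x$, and $\tau D_i$ commutes with $\T_0$.

\subsection{Null structure of the Lorentz force}
\begin{lemma}\label{null}
For every two-form $G$,
\begin{equation}\label{null1}
tK_\nu[G]=\Theta_\nu[G]-G_{\nu i}z^i,\qquad \tau|K[G]|\lesssim|\Theta[G]|+(|z|+\jb v)|G|.
\end{equation}
If $G$ solves Maxwell's equations with current $J$, then
\begin{gather}
|\Theta[\p G]|+|\p\Theta[G]|\lesssim\sum_{|I|\leq1}|G^I|+(t+r)|J|,\label{null2}\\
\Box\Theta_\nu[G]=x^\mu(\p_\nu J_\mu-\p_\mu J_\nu)-2J_\nu=\Omega_{\mu\nu}J^\mu-SJ_\nu-2J_\nu.\label{null3}
\end{gather}
\end{lemma}
\begin{proof}
Since $t\bv=(t,x)-(0,z)$, we have \eqref{null1}. Next,
\[
\Theta_\nu[\p_\lambda G]=(x^\mu\p_\lambda-x_\lambda\p^\mu)G_{\nu\mu}+x_\lambda J_\nu,\qquad \p_\lambda\Theta_\nu[G]=G_{\nu\lambda}+\Theta_\nu[\p_\lambda G],
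\]
which gives \eqref{null2}. Finally, \eqref{null3} follows from $\Box G_{\nu\mu}=\p_\nu J_\mu-\p_\mu J_\nu$ and $\p_\mu J^\mu=0$.
\end{proof}

\subsection{The commuted Vlasov equation}
We define
\begin{gather*}
\Phi_{m,k}=\sum_{|\beta|+|I|=m,\ k(I)=k}|D^\beta\hat Z^If|,\\
\fb^I=\tau|K[F^I]|+|F^I|,\qquad \fd=\tau|K[\p F]|+|K[F]|+|F|.
\end{gather*}

\begin{lemma}\label{commute}
Let $F$ be any smooth two-form and $f$ a smooth solution of $\T_Ff=0$. For $1\leq m\leq N$, along each characteristic,
\begin{equation}\label{comm}
\frac d{dt}\Phi_{m,k}\lesssim\fd\,\Phi_{m,k}+\sum\jb p^{q(k-k')}\,\fb^{I_1}\,\Phi_{m',k'}.
\end{equation}
The sum is over words $I_1$ and pairs $(m',k')\neq(m,k)$ such that
\begin{equation}\label{range}
0\leq k'<m'\leq m,\qquad |I_1|+m'\leq m+1,\qquad k(I_1)+k'\leq k.
\end{equation}
\end{lemma}
\begin{proof}
Write $K=K[F]$. By \eqref{lift},
\[
\T_F\hat Z\phi=(\hat Z+c_Z)\T_F\phi-(\hat ZK_i+c_ZK_i)\p_{p_i}\phi+K_i(\p_{p_i}y_Z)\cdot\nabla_p\phi .
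\]
By induction, $\T_F\hat Z^If$ is a sum of terms
\begin{equation}\label{terms}
\gamma(p)\,K_\nu[F^{I_1}]\,\p_{p_i}\hat Z^{I_2}f,\qquad\gamma\in\mathcal P,
\end{equation}
where $I_1,I_2$ are disjoint subwords of $I$ and $I_2\neq I$. A translation falls on $F$ or on $f$ and leaves $\gamma$ unchanged. A homogeneous letter that is kept in $I_2$ also leaves $\gamma$ unchanged. So if $k(I_2)=k(I)$, then $\gamma$ is constant and $I_1$ is the complement of $I_2$.

Next, we have
\[
(\T_F+|\beta|/\tau)D^\beta\hat Z^If=D^\beta\T_F\hat Z^If+[K_i\p_{p_i},D^\beta]\hat Z^If .
\]
Substitute $\p_{p_i}=\tau(D_i-\M_{il}\p_{x_l})$ and use the Leibniz rule. The right side becomes a sum of terms
\[
\tau D^{\beta_1}\big(\gamma'K_\nu[F^{I_1}]\big)\cdot D^{\beta_2}Y\hat Z^{I_2}f,\qquad Y\in\{D_i,\p_{x_l}\},\quad \gamma'\in\{\gamma,\gamma\M_{il}\},\quad\beta_1+\beta_2=\beta.
\]
The commutator contributes the terms with $I_1$ empty, $I_2=I$, $\gamma$ constant and $\beta_1\neq0$.

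The second factor is bounded by $\Phi_{m',k'}$, where $m'=|\beta_2|+|I_2|+1$ and $k'=k(I_2)$. In the first factor each $p$-derivative comes with $\tau^{-1}$, and $|\nabla_p^\alpha K[G]|\lesssim|G|$ for $\alpha\neq0$. Hence the first factor is bounded by $\jb p^{q(k-k')}$ times a sum of $\fb^{I_1'}$, where $I_1'$ is $I_1$ with at most $|\beta_1|$ translations added. These indices satisfy \eqref{range}.

If $(m',k')=(m,k)$, then either $\beta_1=0$ and $I_1$ is one translation, or $|\beta_1|=1$ and $I_1$ is empty. In both cases the first factor is $O(\fd)$. The term $|\beta|/\tau$ has a favorable sign and can be dropped.
\end{proof}

\subsection{Bootstrap assumption and the proof of Theorem \ref{thm3}}
Here and in sections \ref{wake}--\ref{energy} we have $d=3$, $n=4$, $N=8$. Constants depend on $H,g,E_0,B_0$, but not on $\ep$ or $T$.

We use the standard local theory for symmetric hyperbolic systems \cite{Kato,Wol}. There is a unique maximal smooth solution, and it continues as long as the momentum support and the $H^8$ norms of $f$ and $F$ stay bounded. For small $\ep$ it exists on $[0,2]$, where its $H^{12}$ norm is $O(\ep)$.

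Let $\delta=10^{-4}$ and $\ep_1=\ep^{1-3\delta}$. By a \emph{particle} we mean a characteristic issued from $\operatorname{supp}g$. We assume that on an interval $[0,T]$, $T\geq2$, and for every particle,
\begin{equation}\label{BA}
\sum_{k\leq m\leq8}\|\Phi_{m,k}(t)\|_{L^2_{x,p}}\leq\ep\,(\tau/\ep)^\delta,\qquad |z(t)|\leq(\tau/\ep)^\delta,\qquad |P(t)-P(0)|\leq\ep^{1/2}.
\end{equation}
In particular, $|p|\lesssim1$ and $r\leq C_*\tau$ on $\operatorname{supp}f$, for a fixed $C_*$.

\begin{proof}[Proof of Theorem \ref{thm3}]
For small $\ep$, \eqref{BA} holds on $[0,2]$. By Propositions \ref{propenergy} and \ref{propchar}, its three left sides are $O(\ep\tau^{\delta/2})$, $O(1+\ep\ell^2)$ and $O(\ep_1)$ respectively. This improves \eqref{BA}. On bounded intervals, \eqref{BA} and \eqref{field1} control the $H^8$ norms. Hence the solution is global.

The bounds on $\nabla f$, $z$ and $J$, and the convergence of momenta, follow from the same two propositions. Together with \eqref{moments}, they also give $\|Z^IJ\|_{L^2}\lesssim\ep\tau^{-3/2+\delta}$ for $|I|\leq8$. Proposition \ref{propmax} with $\theta=1/4$ then gives the bound on $F$.
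\end{proof}

\subsection{The iteration and the proof of Theorem \ref{thm4}}
For a two-form $F$ we set
\[
\mathcal W_\theta[F](t)=\sum_{|I|\leq N}\|\jb u^\theta F^I(t)\|_{L^2},\qquad
\|F\|_{\mathcal X}=\|\mathcal W_\theta[F]\|_{L^\infty_t}+\sum_{|I|\leq n}\|\tau^{1+\theta}\Theta[F^I]\|_{L^\infty_{t,x}}.
\]

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\mathcal B=\{\|F\|_{\mathcal X}\leq2C_0\Lambda\}$, where $C_0=C_0(d,\theta)$ is fixed below. By weak lower semicontinuity, $\mathcal B$ is complete for the $L^\infty_tL^2_x$ distance. Given $F\in\mathcal B$, solve $\T_Ff=0$ with data $f_0$. Then solve Maxwell's equations with data $F_0$ and the current $J$ of $f$, and call the solution $\tilde F$.

\medskip\noindent$\bullet$\quad\emph{The map $F\mapsto\tilde F$ preserves $\mathcal B$.}
Apply Proposition \ref{prophigh} with a large $\kappa_0$, and then \eqref{moments}, \eqref{average} and the Cauchy-Schwarz inequality. We obtain
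\begin{equation}\label{Jhigh}
|Z^IJ|\leq C_\Lambda\ep\jb{t+r}^{-d}\quad(|I|\leq n),\qquad \|\jb{t+r}^{d/2}Z^IJ\|_{L^2}\leq C_\Lambda\ep\ell\quad(|I|\leq N),
\end{equation}
as well as $\|\jb x^{N+1}\p^\alpha J(0)\|_{L^2}\leq C_\Lambda\ep$ for $|\alpha|<N$. Eliminating time derivatives by \eqref{evol}, we get $\mathcal W_\theta[\tilde F](0)\lesssim\Lambda+C_\Lambda\ep$. Since $\tau^{\theta-d/2}\ell$ is integrable, Proposition \ref{propmax} propagates this bound for all time.

For $|I|\leq n$, \eqref{null2}, \eqref{KS} and \eqref{Jhigh} now give
\[
|\nabla_x\Theta[\tilde F^I]|\lesssim(\Lambda+C_\Lambda\ep)\jb{t+r}^{-3/2}\jb u^{-1/2-\theta},
\]
and $\Theta[\tilde F^I]\to0$ as $r\to\infty$. Integrating along rays yields $|\Theta[\tilde F^I]|\lesssim(\Lambda+C_\Lambda\ep)\tau^{-1-\theta}$. Thus $\|\tilde F\|_{\mathcal X}\leq C_0\Lambda+C_\Lambda\ep$, which fixes $C_0$, and $\tilde F\in\mathcal B$ for small $\ep$.

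\medskip\noindent$\bullet$\quad\emph{Contraction and uniqueness.}
For $F,F'\in\mathcal B$ we have
\begin{equation}\label{diff}
\T_F(f-f')=K_i[F'-F]\,\p_{p_i}f',\qquad |\nabla_pf'|\leq C_\Lambda\ep\tau\w^{-\kappa_0}.
\end{equation}
The weight $\w$ changes by a bounded factor along characteristics. So \eqref{average} gives
\[
\tau^{d/2}\|(J-J')(t)\|_{L^2}\lesssim\|\w^{\kappa_1}(f-f')(t)\|_{L^2}\leq C_\Lambda\ep\int_0^t(1+s)^{1-d/2}\|(F-F')(s)\|_{L^2}\,ds.
\]
By the energy inequality for \eqref{evol}, the map is a contraction for small $\ep$. Its fixed point is a global classical solution, and the decay estimates are \eqref{KS} and \eqref{Jhigh}.

For uniqueness, let $(f',F')$ be this solution and $(f,F)$ another one. On bounded time intervals, $\jb p$ changes by a bounded factor along the characteristics of $F$. We use \eqref{diff} with the weight $\jb p^d$ in place of $\w^{\kappa_1}$, and conclude by Gronwall's inequality.

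\medskip\noindent$\bullet$\quad\emph{Scattering.}
By \eqref{null1}, \eqref{KS} and the bound on $\nabla_pf$,
\[
|\p_t[f(t,x+tv,p)]|\leq|K[F]|\,|\nabla_pf|\leq C_\Lambda\ep\tau^{-1-\theta}.
\]
This gives $f_\infty$. The free flow of \eqref{evol} is unitary and $\|J\|_{L^2}\leq C_\Lambda\ep\tau^{-d/2}$, so Duhamel's formula gives $F_\infty$. The quantities $\operatorname{div}E_\infty$ and $dB_\infty$ do not depend on $t$ and tend to zero as distributions. Hence they vanish.
\end{proof}

\section{Weighted estimates for the Maxwell part}\label{maxwell}

\begin{proposition}\label{propmax}
Let $d\geq3$ and $0<\theta<1$. If $F$ solves Maxwell's equations with current $J$, then
\begin{equation}\label{weighted}
\mathcal W_\theta[F](t)\lesssim\mathcal W_\theta[F](0)+\sum_{|I|\leq N}\int_0^t\|\jb{s+r}^\theta Z^IJ(s)\|_{L^2}\,ds.
\end{equation}
For every two-form $F$ and $|I|\leq n+1$,
\begin{equation}\label{KS}
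|F^I(t,x)|\lesssim\jb{t+r}^{-(d-1)/2}\jb u^{-1/2-\theta}\,\mathcal W_\theta[F](t).
\end{equation}
\end{proposition}
\begin{proof}
Let $W_\mu(t)\psi=\p_\mu\phi$, where $\phi=|\nabla|^{-1}\sin(t|\nabla|)\psi$. We claim that
\begin{equation}\label{prop}
\|\jb{t-r}^\theta W_\mu(t)\psi\|_{L^2}\lesssim\|\jb x^\theta\psi\|_{L^2},\qquad0\leq\theta\leq1.
\end{equation}
This is clear for $\theta=0$. By interpolation with change of measure \cite{SW}, it suffices to treat $\theta=1$. By \eqref{gain}, we need only bound $\|Z\phi\|_{L^2}$ for homogeneous $Z$. The free waves $(t\p_i+x_i\p_t)\phi$, $\Omega_{ik}\phi$ and $S\phi$ have Cauchy data
\[
(x_i\psi,\,0),\qquad(0,\,\p_k(x_i\psi)-\p_i(x_k\psi)),\qquad(0,\,\operatorname{div}(x\psi)-(d-1)\psi).
\]
By Hardy's inequality, these are bounded in $L^2\times\dot H^{-1}$ by $C\|r\psi\|_{L^2}$. This proves \eqref{prop}.

We solve $\Box E=-\nabla\rho-\p_tj$ and $\Box B_{ik}=\p_ij_k-\p_kj_i$, and integrate the term $\p_tj$ by parts in time:
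\begin{align*}
E_i(t)&=W_0(t)E_i(0)+W_k(t)B_{ik}(0)-\int_0^t\big(W_0(t-s)j_i+W_i(t-s)\rho\big)\,ds,\\
B_{ik}(t)&=W_0(t)B_{ik}(0)+W_k(t)E_i(0)-W_i(t)E_k(0)+\int_0^t\big(W_i(t-s)j_k-W_k(t-s)j_i\big)\,ds.
\end{align*}
Apply these formulas to each $F^I$. Since $\jb{t-r}\leq\jb{t-s-r}+s$, \eqref{weighted} follows from \eqref{prop}.

The Klainerman-Sobolev inequality \cite{Kl,Hbook} states that
\[
\jb{t+r}^{(d-1)/2}\jb u^{1/2}|\phi(t,x)|\lesssim\sum_{|I|\leq\lfloor d/2\rfloor+1}\|Z^I\phi(t)\|_{L^2}.
\]
The smooth weight $\varpi=\big(1+(t^2-r^2)^2/(1+t^2+r^2)\big)^{\theta/2}$ satisfies $\varpi\approx\jb u^\theta$ and $|Z^I\varpi|\lesssim\varpi$. We apply the inequality to the components of $\varpi F^I$. As $n+\lfloor d/2\rfloor+2\leq N$, this gives \eqref{KS}.
\end{proof}

\section{The Cherenkov wake in dimension three}\label{wake}

The goal of this section is the following proposition.

\begin{proposition}\label{propwake}
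Under the bootstrap assumption \eqref{BA}, the following estimates hold on $[0,T]$:
\begin{gather}
\mathcal W_{1/4}[F]\lesssim\ep_1,\qquad |F^I|\lesssim\ep_1\tau^{-1}\jb u^{-3/4}\quad(|I|\leq5),\qquad |J|\lesssim\ep_1\tau^{-3+3\delta},\label{field1}\\
|\Theta[F^I]|\lesssim\ep\ell/\tau\quad(|I|\leq4),\label{field2}\\
\|\Theta[F^I](t)\|_{L^2(r\leq C_*\tau)}\lesssim\ep\tau^{1/2}\ell+\sum_{I'\subset I}\int_0^t(1+s)\|Z^{I'}J(s)\|_{L^2}\,ds\quad(|I|\leq8).\label{field3}
\end{gather}
Moreover, if $t\geq1$ and $|u|\leq t/2$, then
\begin{equation}\label{field4}
\Big|x\cdot E-\frac{\ep\,\CC(x/r)}{4\pi}\frac{\log t}t\Big|\lesssim\frac\ep t\big(\log(2+|u|)+\ep^\delta\ell\big).
\end{equation}
\end{proposition}

The proof is given in subsection \ref{proofwake}. Let $J_\lin$ be the current of $\ep g(x-tv,p)$, and let $F_\lin$ be the Maxwell field with this current and the same data as $F$. We set $\tilde J=J-J_\lin$.

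By \eqref{BA}, the $p$-support of $f(t,x,\cdot)$ has measure $O((\tau/\ep)^{3\delta}\tau^{-3})$. So \eqref{moments} gives
\begin{equation}\label{roughJ}
|J|\lesssim\ep(\tau/\ep)^{3\delta}\tau^{-3},\qquad \|Z^IJ\|_{L^2}\lesssim\ep(\tau/\ep)^{3\delta}\tau^{-3/2}\quad(|I|\leq8).
\end{equation}

\subsection{The wake of the linear solution}
\begin{lemma}\label{linear}
For every $I$ we have $|Z^IJ_\lin|\lesssim\ep\tau^{-3}$ and $|\Theta[F_\lin^I]|\lesssim\ep\ell/\tau$. For $t\geq1$ and $|u|\leq t/2$,
\[
x\cdot E_\lin=\frac{\ep\,\CC(x/r)}{4\pi}\frac{\log t}t+O\Big(\frac{\ep\log(2+|u|)}t\Big).
\]
\end{lemma}
\begin{proof}
Change variables from $p$ to $x-tv$. For $t\geq1$ this gives $J_\lin=\ep t^{-3}\mathcal J(x/t,1/t)$, where $\mathcal J\in C_c^\infty(\R^3\times[0,1])$ and $\mathcal J(w,0)=R(w)(1,w)$. Every $Z$ preserves functions of the form $t^{-3}\mathcal J(x/t,1/t)$. This proves the first bound.

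By \eqref{null3}, $\Box\Theta[F^I_\lin]=\mathcal S$, where $\mathcal S=O(\ep\tau^{-3})$ is supported in $r\lesssim\tau$. The retarded solution is
\begin{equation}\label{ret}
\int_0^t\frac1{4\pi(t-s)}\int_{|y-x|=t-s}\mathcal S(s,y)\,dS(y)\,ds.
\end{equation}
The sphere meets the support in a set of area $O(\min\{1+s,t-s\}^2)$. So the integrand in $s$ is $O(\ep\tau^{-1}(1+s)^{-1})$, and \eqref{ret} is $O(\ep\ell/\tau)$.

The free wave with data $(\phi_0,\phi_1)$ is bounded by the mean of $|\phi_0|+t|\nabla\phi_0|+t|\phi_1|$ over a sphere of radius $t$. The means of $\jb y^{-1}$, $\jb y^{-2}$, $\jb y^{-3}$ over such a sphere are $O(\tau^{-1})$, $O(\tau^{-2}\ell)$, $O(\tau^{-2})$ respectively. By \eqref{data3}, at $t=0$ we have $\Theta[F_\lin^I]=O(\ep\jb x^{-1})$ and $\p\Theta[F^I_\lin]=O(\ep\jb x^{-2})$. This proves the second bound.

Now consider $x\cdot E_\lin=-\Theta_0[F_\lin]$. Its data are $(\ep Q_0\jb x^{-1}+\phi_0,\phi_1)$, where $\phi_0=O(\ep\jb x^{-2})$ and $|\nabla\phi_0|+|\phi_1|=O(\ep\jb x^{-3})$. The radial term evolves to
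\[
\frac{\ep Q_0}{2r}\Big(\frac{r+t}{\jb{r+t}}+\frac{r-t}{\jb{r-t}}\Big).
\]
So the data contribute $O(\ep/t)$. For $t\geq1$, the source is
\begin{gather*}
-x\cdot\nabla\rho_\lin-x\cdot\p_tj_\lin-2\rho_\lin=\ep t^{-3}\mathcal R(x/t)+O(\ep t^{-4}),\\
\mathcal R(w)=(|w|^2-1)\,w\cdot\nabla R+(4|w|^2-2)R.
\end{gather*}
Let $\omega=x/r$. On the plane $w=\omega+b$, $b\perp\omega$, we have $\int|b|^2\,b\cdot\nabla R\,db=-4\int|b|^2R\,db$. By \eqref{defC}, the integral of $\mathcal R$ over this plane equals $\CC(\omega)$.

In \eqref{ret}, the remainder $O(\ep s^{-4})$ contributes $O(\ep/t)$. For a large constant $C_1$, the ranges $s\leq\jb u$ and $s\geq t/C_1$ contribute $O(\ep t^{-1}\log(2+|u|))$. In the remaining range put $w=y/s$. The equation of the sphere becomes
\[
w\cdot\omega=\Big(1+\frac us\Big)\Big(1-\frac{u+s}{2r}\Big)+\frac{s|w|^2}{2r}.
\]
For bounded $w$ this is a graph over $\omega^\perp$, of height $1+O(|u|/s+s/t)$ and slope $O(s/t)$. Hence the integrand in \eqref{ret} is
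\[
\frac\ep{4\pi ts}\big(\CC(\omega)+O(|u|/s+s/t)\big).
\]
Integrating over $\jb u\leq s\leq t/C_1$ gives the claim. If this range is empty, then $\log t\lesssim\log(2+|u|)$ and the claim holds as well.
\end{proof}

\subsection{The nonlinear part of the current}
The bound \eqref{roughJ} loses a power of $\tau$. We remove this loss by interpolating with the weak convergence of the rescaled current.

\begin{lemma}\label{current}
Under the bootstrap assumption \eqref{BA}, for $|I|\leq7$ and $t\leq T$,
\[
\int_0^t\|Z^I\tilde J(s)\|_{L^1}\frac{ds}{1+s}\lesssim\ep(1+\ep^\delta\ell).
\]
\end{lemma}
\begin{proof}
Let $1\leq\lambda\leq T/2$ and $\varrho=\ep/\lambda$. On $\Pi=[1,2]\times\R^3$ write $\phi_\lambda(t,x)=\lambda^3\phi(\lambda t,\lambda x)$. Set $U=\tilde J_\lambda-\tilde J_{\lambda/2}$ if $\lambda\geq2$, and $U=\tilde J_\lambda$ otherwise. Then $U$ is supported in a fixed bounded set.

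Let $Z_\lambda^I$ be $Z^I$ with each translation divided by $\lambda$. Then
\begin{equation}\label{rescale}
Z_\lambda^I\tilde J_\lambda=(Z^I\tilde J)_\lambda,\qquad |Z_\lambda^I\tilde J_{\lambda/2}|\leq|(Z^I\tilde J)_{\lambda/2}|.
\end{equation}
So \eqref{roughJ} and Lemma \ref{linear} give
\begin{equation}\label{strong}
\|Z_\lambda^IU\|_{L^2(\Pi)}\lesssim\ep\varrho^{-3\delta},\qquad|I|\leq8.
\end{equation}

Let $\|\varphi\|_{C^1}\leq1$ and $t\in[1,2]$. We have
\[
\int J_\lambda(t,x)\varphi(x)\,dx=\ep\iint g\,\big(1,V(\lambda t)\big)\,\varphi\big(X(\lambda t)/\lambda\big)\,dx\,dp,
\]
and the same formula holds for $J_\lin$ with straight lines. Comparing each particle with its straight line gives $|\int U\varphi\,dx|\lesssim\ep\cdot\ep^{1/2}$.

On the other hand, $\frac d{ds}(X/s)=-z/s^2$ and $V=(X-z)/s$. So $X/s$ and $V$ vary by $O(\varrho^{-\delta}/\lambda)$ for $s\approx\lambda$. Comparing the scales $\lambda$ and $\lambda/2$ gives $|\int U\varphi\,dx|\lesssim\ep\varrho^{-\delta}/\lambda$; for $\lambda<2$ this bound is trivial. The geometric mean of the two bounds yields
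\begin{equation}\label{weak}
\Big|\int U(t,x)\varphi(x)\,dx\Big|\lesssim\ep\varrho^{1/5}.
\end{equation}

Let $0<\eta<1$. Let $\chi$ be a fixed smooth function of $(t^2-r^2)/\eta$ that equals $0$ for $|t^2-r^2|\leq\eta$ and $1$ for $|t^2-r^2|\geq2\eta$. By the identity before \eqref{gain}, $(t^2-r^2)^{|\alpha|}\p^\alpha$ is a combination of homogeneous words of length at most $|\alpha|$, with polynomial coefficients. Thus \eqref{strong} and \eqref{weak} give
\[
\|\chi U\|_{H^8(\Pi)}\lesssim\ep\eta^{-8}\varrho^{-3\delta},\qquad \|\chi U\|_{L^2_tH^{-3}_x}\lesssim\ep\eta^{-1}\varrho^{1/5}.
\]
We interpolate first in $x$, to bound the $L^2(\Pi)$ norm, and then between $L^2(\Pi)$ and $H^8(\Pi)$. This gives $\|\chi U\|_{H^7(\Pi)}\lesssim\ep\eta^{-8}\varrho^{1/80-3\delta}$. The part of $\operatorname{supp}U$ where $|t^2-r^2|\leq2\eta$ has measure $O(\eta)$, and there we use \eqref{strong}. With $\eta=\varrho^{1/800}$, we obtain for $|I|\leq7$
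\[
\|Z^I_\lambda U\|_{L^1(\Pi)}\lesssim\ep\varrho^{-3\delta}\big(\eta^{-8}\varrho^{1/80}+\eta^{1/2}\big)\lesssim\ep\varrho^\delta.
\]
Using \eqref{rescale} and summing over $\lambda,\lambda/2,\dots$, we conclude that
\[
\lambda^{-1}\int_\lambda^{2\lambda}\|Z^I\tilde J(s)\|_{L^1}\,ds\lesssim\ep^{1+\delta}.
\]
The interval $[0,2]$ contributes $O(\ep)$ by the local theory. The interval $[2,t]$ is covered by $O(\ell)$ intervals $[\lambda,2\lambda]\subset[1,T]$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propwake}}\label{proofwake}
By \eqref{data3}, $\mathcal W_{1/4}[F](0)\lesssim\ep$. So \eqref{field1} follows from \eqref{roughJ} and Proposition \ref{propmax}.

Let $G=(F-F_\lin)^I$. This field has compact spatial support, and its initial data are $O(\ep)$ in $C^2$. H\"ormander's inequality \cite{HL1} states that if $\phi$ has zero Cauchy data in $\R^{1+3}$, then
\[
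(1+t+r)|\phi(t,x)|\lesssim\sum_{|I'|\leq2}\int_0^t\!\!\int_{\R^3}\frac{|Z^{I'}\Box\phi(s,y)|}{1+s+|y|}\,dy\,ds.
\]
For $|I|\leq4$ we combine it with \eqref{null3} and Lemma \ref{current}. The data contribute $O(\ep/\tau)$, so
\[
|\Theta[G]|\lesssim\ep\tau^{-1}(1+\ep^\delta\ell).
\]
Together with Lemma \ref{linear}, this proves \eqref{field2} and \eqref{field4}.

For \eqref{field3} we use the conformal energy, as in \cite{CK}. In this paragraph $(E,B)$ and $(\rho,j)$ denote $G$ and its current. Set
\begin{align*}
2e&=(t^2+r^2)(|E|^2+|B|^2)-4t\,x\cdot(E\times B)\\
&=|tE+x\times B|^2+|tB-x\times E|^2+(x\cdot E)^2+(x\cdot B)^2.
\end{align*}
Then $|\Theta[G]|^2+u^2|E|^2\lesssim e$. The energy and momentum balance laws give
\[
\frac d{dt}\int e\,dx=\int\big(2t\rho\,x\cdot E-2t\,j\cdot(tE+x\times B)+(t^2-r^2)E\cdot j\big)dx\lesssim\|(t+r)(\rho,j)\|_{L^2}\|e^{1/2}\|_{L^2}.
\]
Therefore
\[
\|\Theta[G](t)\|_{L^2}\lesssim\ep+\sum_{I'\subset I}\int_0^t(1+s)\|Z^{I'}\tilde J(s)\|_{L^2}\,ds.
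\]
Together with Lemma \ref{linear}, this proves \eqref{field3}.\qed

\section{Estimates of the characteristics in dimension three}\label{char}

We define
\[
\zeta(t)=1+\ep\ell^2,\qquad \fa(t,x)=\ep_1\tau^{-1}\big(\jb u^{-3/4}+\zeta\jb u^{-7/4}\big).
\]
From \eqref{null1}, \eqref{null2}, \eqref{gain} and \eqref{field1}, we have
\begin{equation}\label{dla}
\fd\lesssim\fa\qquad\text{wherever }|v|\lesssim1\text{ and }|z|\lesssim\zeta.
\end{equation}

\begin{proposition}\label{propchar}
Under the bootstrap assumption \eqref{BA}, for small $\ep$, every particle satisfies
\begin{equation}\label{traj}
|z(t)|\lesssim\zeta(t),\qquad\int_0^T\fa(t,X(t))\,dt\leq\ep^{1/4},\qquad\int_0^T|\dot P|\,dt\lesssim\ep_1.
\end{equation}
Moreover, for all $t\leq T$ and $x\in\R^3$,
\begin{equation}\label{support}
|\{p:(x,p)\in\operatorname{supp}f(t)\}|\lesssim\tau^{-3}.
\end{equation}
\end{proposition}

We first prove two lemmas. By \eqref{cond} and compactness, there is $c_0>0$ such that $|\CC(\omega)|\geq c_0$ whenever $\omega\in\Sp$ and $\operatorname{dist}(\omega,\mathcal V)\leq c_0$.

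\begin{lemma}\label{drift}
There are constants $c_1>0$ and $L\geq1$ such that the following holds for small $\ep$, with $t_1=\exp(L\ep^{-1/2})$. Suppose that a particle satisfies $\int_0^t\fa\,ds\leq\ep^{1/4}$ for some $t\leq T$. Then $|z|\lesssim\zeta$ on $[0,t]$.

If in addition $t\geq t_1$ and $|u(t)|\leq\log^3t$, then $\omega_0=V(0)/|V(0)|$ is well defined, and
\[
|\CC(\omega_0)|\geq c_0,\qquad|X(t)/t-\omega_0|\lesssim\ep^{1/2},\qquad-\operatorname{sgn}(\CC(\omega_0))\,z(t)\cdot\omega_0\geq4c_1\ep\log^2t.
\]
\end{lemma}
\begin{proof}
The implicit constants in this proof do not depend on $L$. By \eqref{null1},
\begin{equation}\label{zdot}
\dot z(s)=-\M(P)\big(sE+X\times B-z\times B\big).
\end{equation}
So $|\dot z|\lesssim\ep\ell/\tau+\fa|z|$ by \eqref{field1} and \eqref{field2}. Gronwall's inequality gives $|z|\lesssim\zeta$. For $0<s\leq t$ it follows that
\begin{equation}\label{ray}
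X(s)-\frac stX(t)=s\int_s^t\frac{z(s')}{s'^2}\,ds'=O(\zeta(s)).
\end{equation}

Now assume $t\geq t_1$ and $|u(t)|\leq\log^3t$. Then \eqref{ray} gives $|u(s)|\lesssim\ell(s)^3$ for $1\leq s\leq t$. By \eqref{BA}, $|X(s)/s-V(0)|\lesssim\ep^{1/2}+1/s$. Taking $s=t$ shows that $|V(0)|=1+O(\ep^{1/2})$. Hence $|\CC(\omega_0)|\geq c_0$, and
\[
|X(s)/s-\omega_0|\lesssim\ep^{1/2}+1/s.
\]

Since $H$ is radial, $\M(P(0))\omega_0=b_0\omega_0$, where $b_0\geq b_*>0$ uniformly on $\operatorname{supp}g$. Also $\M(P(s))=\M(P(0))+O(\ep^{1/2})$, and $(X/s)\cdot(sE+X\times B)=X\cdot E$. Thus \eqref{zdot} gives, for $1\leq s\leq t$,
\[
\omega_0\cdot\dot z=-b_0\,X\cdot E+O\big((\ep^{1/2}+1/s)\,\ep\ell/s+\fa\zeta\big).
\]
Once $s$ exceeds a fixed constant we have $|u(s)|\leq s/2$, so \eqref{field4} applies. We integrate in $s$ and use that $\CC$ is Lipschitz:
\[
z(t)\cdot\omega_0=-\frac{b_0\,\CC(\omega_0)}{8\pi}\,\ep\log^2t+O\big(1+\ep\ell\log\ell+\ep^{1+\delta}\ell^2\big).
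\]
As $\log t\geq L\ep^{-1/2}$, the error is $O(L^{-2}+\ep^\delta)\,\ep\log^2t$. We take $c_1=b_*c_0/(40\pi)$, then $L$ large, and then $\ep$ small.
\end{proof}

From now on $c_1$ and $L$ are fixed.

\begin{lemma}\label{once}
Let $X:[0,T']\to\R^3$ be a $C^1$ curve, and let $z=X-t\dot X$. Suppose that for a fixed sign $\sigma$,
\begin{equation}\label{transversal}
\sigma\,z\cdot\frac X{|X|}\geq3c_1\ep\log^2t\qquad\text{whenever }t\geq t_1\text{ and }|u|\leq c_1\ep\log^2t.
\end{equation}
Then $\int_0^{T'}\fa(t,X(t))\,dt\lesssim\ep_1\ep^{-1/2}$.
\end{lemma}
\begin{proof}
For $t\leq t_1$ we have $\zeta\lesssim1$, so this range contributes $O(\ep_1\ep^{-1/2})$. For $t\geq t_1$ put $\xi=\log t$, so that $\zeta\approx\ep\xi^2$. The set where $|u|>c_1\ep\xi^2$ contributes at most
\[
C\ep_1\int_{\ep^{-1/2}}^\infty(\ep\xi^2)^{-3/4}d\xi\lesssim\ep_1\ep^{-1/2}.
\]

Let $\mathcal Z$ be the set where $t\geq t_1$ and $|u|\leq c_1\ep\xi^2$. Since $du/d\xi=u-z\cdot X/|X|$, we have $-\sigma\,du/d\xi\geq2c_1\ep\xi^2$ on $\mathcal Z$. So $-\sigma u/(\ep\xi^2)$ has a positive derivative whenever its value lies in $[-c_1,c_1]$. Hence $\mathcal Z$ is an interval, and $u$ is monotone on it. There $\jb u\lesssim\zeta\lesssim|du/d\xi|$. Therefore $\mathcal Z$ contributes at most $C\ep_1\int_\R\jb u^{-7/4}du$.
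\end{proof}

\begin{proof}[Proof of Proposition \ref{propchar}]
Suppose that a particle satisfies $\int_0^{T'}\fa\,dt\leq\ep^{1/4}$. Then Lemma \ref{drift} implies \eqref{transversal} on $[0,T']$. Indeed, replacing $\omega_0$ by $X/|X|$ costs only $O(\ep^{1/2}\zeta)$. Lemma \ref{once} then improves the bound to $C\ep^{1/2-3\delta}$. By continuity, the first two estimates in \eqref{traj} hold on $[0,T]$. The third follows from
\[
|\dot P|\lesssim\tau^{-1}\big(|\Theta[F]|+\zeta|F|\big)\lesssim\ep_1\ell^2\tau^{-2}.
\]

For \eqref{support} we compare two particles through the same point, as in \cite{BD,GS87}. Suppose that $X_0(t_*)=X_1(t_*)$. For $a\in[0,1]$ let $X_a=(1-a)X_0+aX_1$, with corresponding $V_a$ and $z_a$. By \eqref{ray}, $|X_1-X_0|\lesssim\zeta$ on $[0,t_*]$.

Suppose that $t\geq t_1$ and $\big||X_a(t)|-t\big|\leq c_1\ep\log^2t$. Then Lemma \ref{drift} applies to both particles at time $t$. Their vectors $\omega_0$ are within $O(\ep^{1/2})$ of $X_a/|X_a|$, so $\CC$ has the same sign at both. Since $z_a=(1-a)z_0+az_1$, the curve $X_a$ satisfies \eqref{transversal}. By Lemma \ref{once}, the function $\bar\fa(t)=\int_0^1\fa(t,X_a(t))\,da$ has integral at most $\ep^{1/4}$ over $[0,t_*]$.

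The range of $v$ is a ball or $\R^3$, and $V_a$ stays in a compact subset of it. So we may regard $\M K$ as a smooth function of $v$ along the segment. By \eqref{dla},
\[
|\dot z_1-\dot z_0|=t|\dot V_1-\dot V_0|\lesssim\bar\fa\,\big(|X_1-X_0|+t|V_1-V_0|\big)\lesssim\bar\fa\,\sup_{[0,t_*]}|z_1-z_0|.
\]
In the last step we used $|X_1-X_0|\leq\sup|z_1-z_0|$, which follows from the identity in \eqref{ray}. Hence
\[
t_*|V_1(t_*)-V_0(t_*)|\leq\sup_{[0,t_*]}|z_1-z_0|\leq2|X_1(0)-X_0(0)|\lesssim1.
\]
Since $p\mapsto v$ is bi-Lipschitz on bounded sets, \eqref{support} follows.
\end{proof}

\section{Energy estimate for the Vlasov part in dimension three}\label{energy}

\begin{proposition}\label{propenergy}
Under the bootstrap assumption \eqref{BA}, for small $\ep$, we have $\Phi_{1,0}\lesssim\ep$ and $\|\Phi_{m,k}(t)\|_{L^2}\lesssim\ep\tau^{\delta/2}$ for $k\leq m\leq8$.
\end{proposition}
\begin{proof}
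The case $m=0$ is conservation of $\|f\|_{L^2}$. By \eqref{dla} and \eqref{traj}, $\fd$ has a bounded integral along particles. So Lemma \ref{commute} gives
\begin{equation}\label{duhamel}
\Phi_{m,k}(t)\lesssim\Phi_{m,k}(0)+\sum\int_0^t\fb^{I_1}\Phi_{m',k'}\,ds
\end{equation}
along each particle. Here $(m',k')<(m,k)$ in the lexicographic order, and $\Phi_{m,k}(0)=O(\ep)$.

On $\operatorname{supp}f$ we have $\fb^I\lesssim|\Theta[F^I]|+\zeta|F^I|$. For $|I|\leq4$ this is $O(\ell^2/\tau)$, by \eqref{field1} and \eqref{field2}. The sum in \eqref{duhamel} is empty when $(m,k)=(1,0)$. By induction,
\begin{equation}\label{low}
\Phi_{1,0}\lesssim\ep,\qquad\Phi_{m,k}\lesssim\ep\ell^C\quad(m\leq4).
\end{equation}

Let $\mathcal E_{m,k}(t)=\sup_{s\leq t}\|\Phi_{m,k}(s)\|_{L^2}$. We take the $L^2$ norm of \eqref{duhamel}, using that the flow preserves measure. A term with $|I_1|\leq4$ has norm at most $C\ell^2\tau^{-1}\mathcal E_{m',k'}$.

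If $|I_1|\geq5$, then $m'\leq4$. Put
\[
\mathcal E'=\sum_{m''\leq|I_1|,\ k''\leq k(I_1)}\mathcal E_{m'',k''}.
\]
By \eqref{moments} and \eqref{support}, $\|Z^{I'}J\|_{L^2}\lesssim\tau^{-3/2}\mathcal E'$ for $I'\subset I_1$. Then \eqref{support}, \eqref{field1} and \eqref{field3} give
\begin{align*}
\|\fb^{I_1}\Phi_{m',k'}\|_{L^2}&\lesssim\tau^{-3/2}\|\Phi_{m',k'}\|_{L^\infty}\big(\|\Theta[F^{I_1}]\|_{L^2(r\leq C_*\tau)}+\zeta\|F^{I_1}\|_{L^2}\big)\\
&\lesssim\tau^{-1}\|\Phi_{m',k'}\|_{L^\infty}(\ell+\mathcal E').
\end{align*}
By \eqref{range}, every pair occurring in $\mathcal E'$ is at most $(m,k)$. The pair $(m,k)$ itself occurs only if $|I_1|=m$. In that case $(m',k')=(1,0)$, for which \eqref{low} has no logarithm. Therefore
\[
\mathcal E_{m,k}(t)\lesssim\ep\ell^C+\ep\int_0^t\frac{\mathcal E_{m,k}(s)}{1+s}\,ds+\ell^C\sum_{(m',k')<(m,k)}\mathcal E_{m',k'}(t).
\]
Gronwall's inequality and induction give $\mathcal E_{m,k}\lesssim\ep\tau^{C\ep}\ell^C\lesssim\ep\tau^{\delta/2}$.
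\end{proof}

\section{Estimates for the Vlasov part in higher dimensions}\label{high}

In this section $d\geq4$, $0<\theta<1/2$, and $F$ is a given two-form.

\begin{proposition}\label{prophigh}
For each $\kappa_0$ there is $\kappa=\kappa(\kappa_0,d,H)$ with the following property. Let $\|F\|_{\mathcal X}\leq\Lambda$, where $\Lambda\geq1$, and let $\T_Ff=0$ with $f_0$ as in \eqref{data4}. Then $\w$ changes by at most a factor $C_\Lambda$ along each characteristic, and
\[
\w^{\kappa_0}\Phi_{m,k}\leq C_\Lambda\ep\quad(m\leq n),\qquad\|\w^{\kappa_0}\Phi_{m,k}(t)\|_{L^2}\leq C_\Lambda\ep\ell\quad(m\leq N).
\]
\end{proposition}

We set
\[
h(t,x)=\jb{t+r}^{-3/2}\jb u^{-1/2-\theta},\qquad\fa_*=\tau^{-1-\theta}+(|z|+|v|)\,h.
\]
By \eqref{KS} and \eqref{null1},
\begin{equation}\label{bla}
|F^I|\lesssim\Lambda h,\qquad\fd+\fb^I\lesssim\Lambda\fa_*\qquad(|I|\leq n).
\end{equation}
The main step is to integrate $\fa_*$ uniformly over all characteristics. We begin with straight lines.

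\begin{lemma}\label{lines}
Uniformly in $a,b\in\R^d$, we have $\displaystyle\int_1^\infty(1+|a|)\,h(t,a+tb)\,dt\lesssim1$.
\end{lemma}
\begin{proof}
Since $h\leq t^{-3/2}$, we may assume $|a|\geq1$. Let $r=|a+tb|$.

Where $r\geq2t$, we have $h\lesssim r^{-2-\theta}$ and $|a|\leq r(1+|b|)$. This region contributes at most
\[
C\int_1^\infty t^{-1-\theta}dt+C\int_\R|b|\jb{a+tb}^{-1-\theta}dt\lesssim1.
\]

Where $r\leq2t$, we factor $r^2-t^2=|a|^2(1-t/s_1)(1-t/s_2)$, with nonzero $s_i\in\mathbb C\cup\{\infty\}$. Let
\[
y_i(t)=|a|\big(t^{-1/2}-t^{1/2}/|s_i|\big).
\]
Then $3|u|\geq|r^2-t^2|/t\geq|y_1y_2|\geq\min_iy_i^2$. Moreover, $-y_i'\geq|a|t^{-3/2}/2$. Hence
\[
|a|\,h\lesssim\sum_{i=1,2}|y_i'|\,(1+y_i^2)^{-1/2-\theta}.
\]
Each $y_i$ is monotone, so the integral of the right side is bounded.
\end{proof}

\begin{lemma}\label{curves}
If $\|F\|_{\mathcal X}\leq\Lambda$, then every characteristic is global and satisfies $\int_0^\infty\fa_*\,dt\leq C_\Lambda$.
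\end{lemma}
\begin{proof}
Characteristics are global because $|\dot P|\lesssim\Lambda\jb P$. By \eqref{bla},
\begin{equation}\label{acc}
\tau(|\dot P|+|\dot V|)+|\dot z|\lesssim\Lambda\fa_*.
\end{equation}
Let $L=C_2\Lambda^2$ with $C_2$ large.

\medskip\noindent$\bullet$\quad\emph{The range $t\geq L$.}
Suppose that $\int_L^{T'}t|\dot V|\,dt\leq L$. Let $a+tb$ be the tangent line to $X$ at time $T'$, so that $a=z(T')$. On $[L,T']$ we have
\[
|z(t)-a|\leq L,\qquad|X(t)-a-tb|\leq\int_t^{T'}(s-t)|\dot V|\,ds\leq L.
\]
It follows that $h(t,X(t))\lesssim L^{-3/2}h\big(t/L,(a+tb)/L\big)$. Rescaling and using Lemma \ref{lines}, we get
\[
\int_L^{T'}|z|\,h\,dt\lesssim L^{1/2}\int_1^\infty(1+|a|/L)\,h(s,a/L+sb)\,ds\lesssim L^{1/2}.
\]
For $t\geq1$ we also have $|v|h\leq(|z|+r)h/t\leq|z|h+t^{-3/2}$. Hence $\int_L^{T'}\fa_*\,dt\lesssim L^{1/2}$. By \eqref{acc}, $\int_L^{T'}t|\dot V|\,dt\leq C\Lambda L^{1/2}\leq L/2$. By continuity, these bounds hold with $T'=\infty$.

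\medskip\noindent$\bullet$\quad\emph{The range $t\leq L$.}
Here $\fa_*\leq C_\Lambda(1+|V|\jb X^{-2})$ and $|\dot V|\leq C_\Lambda(1+|V|)\jb X^{-2}$. Let $V_*$ be large, depending on $\Lambda$. If $|V|\leq V_*$ on $[0,L]$, we are done.

Otherwise choose $t_0\leq L$ such that $b=V(t_0)$ satisfies $|b|>V_*$. Consider an interval around $t_0$ on which $|V-b|\leq|b|/2$. There $X\cdot b/|b|$ increases at rate at least $|b|/2$. So the integral of $(1+|V|)\jb X^{-2}$ over this interval is $O(1)$. Hence $|V-b|\leq C_\Lambda\leq|b|/4$ on it. By continuity the interval can be taken to be $[0,L]$, and $\int_0^L\fa_*\,dt\leq C_\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prophigh}]
Constants in this proof depend on $\Lambda$. By Lemma \ref{curves} and \eqref{acc}, $z$ and $P$ stay within a bounded distance of their initial values. This proves the claim on $\w$.

We may assume that $F$ and $f_0$ are smooth. Indeed, mollify $F$ in $(t,x)$ at scale $\eta\leq1$, with a kernel $\chi$ supported in $t<0$. Then
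\[
\mathcal L_Z(F*\chi_\eta)=(\mathcal L_ZF)*\chi_\eta+F*\tilde\chi_\eta,\qquad\tilde\chi=\p_\mu\big((Ax)^\mu\chi\big).
\]
Also, commuting $\Theta$ with a convolution of $F^I$, $|I|\leq n$, costs $O(\tau^{-3/2})$. So the mollified fields are uniformly bounded in $\mathcal X$. We mollify $f_0$ as well. The flows converge locally uniformly, and the estimates pass to the limit.

At $t=0$ we eliminate time derivatives of $f$ by the equation. A derivative $D^\beta\hat Z^If$ of order $m$ becomes a sum of products
\[
\p^{\alpha_1}F\cdots\p^{\alpha_l}F\;\nabla^\alpha_{x,p}f_0,\qquad\sum_i|\alpha_i|\leq m,\quad|\alpha|\leq m,
\]
with polynomially bounded coefficients. As $N=2n$, at most one $|\alpha_i|$ exceeds $n$. Along a characteristic we put
\[
\Psi_m=\sum_{k\leq m'\leq m}\jb{P(0)}^{-qk}\Phi_{m',k}.
\]
Then, for some $C_3=C_3(d,H)$,
\[
\Psi_n(0)\lesssim\ep\w^{C_3-\kappa},\qquad\Psi_N(0)\lesssim\ep\w^{C_3-\kappa}\Big(1+\sum_{|I|\leq N}|F^I(0,x)|\Big).
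\]

In \eqref{comm}, a term with $|I_1|>n$ has $m'\leq n$. So Lemma \ref{commute} and \eqref{bla} give
\[
\frac d{dt}\Psi_n\lesssim\fa_*\Psi_n,\qquad\frac d{dt}\Psi_N\lesssim\fa_*\Psi_N+\tau\jb P\sum_{|I|\leq N}|F^I|\,\Psi_n.
\]
By Lemma \ref{curves}, $\Psi_n\lesssim\ep\w^{C_3-\kappa}$. For large $\kappa$ this is the pointwise estimate.

We apply Gronwall's inequality to $\Psi_N$, multiply by the weight, and take the $L^2$ norm over initial points. Using \eqref{average} and $d\geq4$, we get for large $\kappa$
\[
\|\w^{\kappa_0+qN}\Psi_N(t)\|_{L^2}\lesssim\ep+\ep\int_0^t(1+s)^{1-d/2}\sum_{|I|\leq N}\|F^I(s)\|_{L^2}\,ds\lesssim\ep\ell .
\]
This proves the $L^2$ estimate.
\end{proof}

\end{document}
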